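\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\CLE}{\operatorname{CLE}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\ud}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{$\SLE_6$ martingales and the two-point connectivity\\ of critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the renormalised probability that two interior points of a simply connected domain lie in the same cluster, in the scaling limit of critical percolation. The boundary may be free, wired, or wired along one arc. The answer is a double integral of Jacobi theta functions. We first derive the Loewner evolution of the elliptic curve branched at the two points and their mirror images. This reduces a family of $\SLE_\kappa$ martingale observables, which at $\kappa=4$ come from an isomonodromic system, to a parabolic equation in one space variable. We then solve this equation at $\kappa=6$ and identify the solution with the connectivity by optional stopping.
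\end{abstract}

\tableofcontents

\section{Introduction}

Critical percolation in the plane has a conformally invariant scaling limit, and its interfaces are Schramm--Loewner evolutions with $\kappa=6$. Cardy's formula~\cite{Car}, proved by Smirnov~\cite{Smi}, gives the probability that two boundary arcs are connected. The corresponding question in the bulk asks for the probability that two interior points of a domain are connected. Conformal covariance leaves this probability undetermined up to a function of the hyperbolic distance between the points. In this article we find that function in closed form.

Our martingales are related to the work of Desiraju, Korzhenkova, and Peltola~\cite{DKP}, which extends that of Dub\'edat~\cite{Dub}. They let the deformation parameters of a linear system evolve under the Loewner flow, and obtain $\SLE_4$ martingales as products of a covariance factor, a tau-function, and a solution of the system. Their computation needs $\kappa=4$. We show that, for four punctures with dihedral monodromy, the shape of the observable survives for every $\kappa$ (Theorem~\ref{thm:mart}). At $\kappa=6$ its last factor can be found explicitly (Proposition~\ref{prop:pde}), and the resulting martingale is the connectivity (Theorem~\ref{thm:main}).

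\subsection{Connection probabilities in critical percolation}

With one interior point, the picture is well understood. Lawler, Schramm, and Werner found the one-arm exponent $5/48$~\cite{LSW}. Exact formulas for connections between an interior point and the boundary were predicted in~\cite{KSZ} and proved in~\cite{BI,Con}. For several interior points, Camia proved that the renormalised connection probabilities converge and are conformally covariant~\cite{Cam}; see also~\cite{GPS}. In the full plane, covariance fixes the two- and three-point functions up to constants, and the three-point constant is known~\cite{DV,ACSW}.

The two-point function in a domain is the first bulk connectivity whose form is not fixed by symmetry. Three recent works address it. Downing, Jacobsen, Nivesvivat, and Saleur predicted it for free and wired boundaries by the conformal bootstrap, as a sum of Virasoro conformal blocks~\cite{DJNS}. Jin, Sun, and Wu express disk two-point functions of conformal loop ensembles as spectral integrals of such blocks~\cite{JSW}. Aru and Lupu computed the two-point function of $\CLE_4$ gaskets using the Gaussian free field~\cite{AL}. As far as we know, no expression in classical functions had been proved or conjectured for percolation, and no formula was available for a boundary wired along an arc.

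\subsection{Martingales, isomonodromy, and elliptic curves}

Place punctures at two points of the upper half-plane and at their mirror images, with exponents $\pm1/4$ and dihedral monodromy. Kitaev and Korotkin solved this isomonodromic system in theta functions~\cite{KK}. The $\SLE_4(-2)$ observable of~\cite{DKP} is then built from powers of distances and theta quotients such as $\theta_3(u+\alpha)/\theta_1(u)$, where $u$ is an elliptic integral between the tip and the force point. Our observables share this factorisation, with other powers and another function in place of the theta quotient. Only regular singularities are involved. As in~\cite{DKP}, the martingale is continued through the collisions of the tip with the force point by its regularity on the diagonal.

Two ideas come from conformal field theory. The elliptic coordinate for four fields of this type is due to Zamolodchikov~\cite{Zam}. Fateev, Litvinov, Neveu, and Onofri solved non-stationary Lam\'e equations with special couplings by integrals of theta functions~\cite{FLNO}, and our integrand is of their type. We observe that percolation has such a coupling, and we find the cycle and the additional diagonal term that select the connectivity. The proofs do not use conformal field theory.

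\subsection{Summary of main results}

Let $D$ be a Jordan domain and $I\subset\partial D$ an arc, possibly empty or the whole boundary. Consider critical site percolation on the triangular lattice in $D$, with the sites along $I$ open and the other boundary sites closed. We write $\bP_I[A\leftrightarrow B]$ for the small mesh limit~\cite{Smi,CN} of the probability that $A$ and $B$ are joined by an open path, which may run along $I$. The cases $I=\partial D$ and $I=\emptyset$ are the \emph{wired} and \emph{free} boundary conditions.

We use the Jacobi theta functions with nome $q=e^{-t}$, normalised as in~\cite{DLMF}, so that $\theta_3(x)=\sum_n q^{n^2}e^{2inx}$ and $4\partial_t\theta_j=\theta_j''$. A missing argument means $x=0$; thus $\theta_1'=\theta_2\theta_3\theta_4$. We set $\zeta_j(x)=\theta_j'(x)/\theta_j(x)$.

Fix distinct points $\lambda_1,\lambda_2\in D$. The configuration has the following conformal invariants.
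\begin{itemize}
\item Map $D$ to the unit disk with $\lambda_1\mapsto0$, and let $k$ be the modulus of the image of $\lambda_2$. Define $t>0$ by $k=\theta_2^2/\theta_3^2$. Then $k':=\sqrt{1-k^2}=\theta_4^2/\theta_3^2$.
\item Let $\omega_j$ be the harmonic measure of $I$ seen from $\lambda_j$.
\item Let $\mu$ be the probability measure on $\partial D$ proportional to the geometric mean of the two harmonic measures, and put $u=\pi\,\mu(\partial D\setminus I)\in[0,\pi]$.
\end{itemize}
In the half-plane, $k=|\lambda_1-\lambda_2|/|\lambda_1-\bar\lambda_2|$ and $\mu\propto \mathrm d\xi/(|\xi-\lambda_1||\xi-\lambda_2|)$.

\subsubsection{The two-point connectivity}

Define
\begin{align}
F(v,w)&=\frac{\theta_3(v)^{2/3}\,\theta_3(w+u)}{\theta_3(v+u)^{4/3}\,\theta_3(w)^{1/2}}\;\Theta\big(u+2v-\tfrac32w\big),
\qquad \Theta(y)=\sum_{n\in\mathbb Z}q^{3n^2/8}e^{iny},\label{eq:F}\\
\phi(u,t)&=F(0,0)+\frac{(\theta_1')^2}{6\pi}\int_{-\pi/2}^{\pi/2}\bigg(\int_{-t/2}^{t/2}\frac{F(v,i\sigma)}{\theta_1(v-i\sigma)^2}\ud\sigma\bigg)\ud v .\label{eq:phi}
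\end{align}
The fractional powers are taken of positive numbers. The order of integration matters, and the inner integral stays bounded as $v\to0$.

\begin{thm}\label{thm:main}
As $\varepsilon\to0$, the ratio
\[
\frac{\bP_I[B(\lambda_1,\varepsilon)\leftrightarrow B(\lambda_2,\varepsilon)]}
{\bP_{\partial D}[B(\lambda_1,\varepsilon)\leftrightarrow\partial D]\;\bP_{\partial D}[B(\lambda_2,\varepsilon)\leftrightarrow\partial D]}
\]
converges to
\begin{equation}\label{eq:R}
\cR=\sqrt{\frac38}\;\frac{1}{(\theta_2\theta_3)^{1/12}\,\theta_4^{1/3}}
\bigg(\frac{\sin\pi\omega_1\,\sin\pi\omega_2}{\theta_1(u)^2}\bigg)^{1/6}\phi(u,t).
\end{equation}
For the wired and free boundary conditions, \eqref{eq:R} is understood by continuity and reads
\begin{equation}\label{eq:Rpm}
\cR_{\mathrm{wired}}=\sqrt{\frac38}\;\frac{\phi(0,t)}{(\theta_2\theta_3)^{5/12}},
\qquad
\cR_{\mathrm{free}}=\sqrt{\frac38}\;\frac{\phi(\pi,t)}{(\theta_2\theta_3)^{5/12}}.
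\end{equation}
\end{thm}

The mesh tends to zero before $\varepsilon$ does. We refer to~\cite{GPS,Cam} for the relation between this renormalisation and connection probabilities of single lattice sites.

\begin{cor}\label{cor:asymp}
As $k\to0$, both $\cR_{\mathrm{wired}}$ and $\cR_{\mathrm{free}}$ are asymptotic to $\sqrt{2/3}\;k^{-5/24}$. As $k\to1$,
\[
\cR_{\mathrm{wired}}\to1,\qquad
\cR_{\mathrm{free}}\sim\frac{\Gamma(1/3)^2}{3\,\Gamma(2/3)}\Big(\frac{1-k^2}{16}\Big)^{1/3}.
\]
\end{cor}

The last constant is the reciprocal of the one in Cardy's formula.

\subsubsection{Martingale observables}

Let $(g_s)_{s\ge0}$ be the Loewner flow of chordal $\SLE_\kappa$ in the upper half-plane, with driving function $x=x_s$. We denote time by $s$, because $t$ is the modulus. The points $\lambda_1,\lambda_2$ and a boundary point $y$ move with the flow. Let $u$ be $\pi$ times the $\mu$-measure of one of the two arcs between $x$ and $y$. Put
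\[
R(\xi)=\prod_{j=1,2}(\xi-\lambda_j)(\xi-\bar\lambda_j),
\]
and let $\Delta$ be the product of the six differences of the roots of $R$. With $\nu=\kappa/4-2$, and with the derivatives of $g_s$ evaluated at the initial points, define
\begin{equation}\label{eq:Z}
Z=|g_s'(y)|^{\frac{6-\kappa}{2\kappa}}\,|g_s'(\lambda_1)g_s'(\lambda_2)|^{\frac{\nu(\nu+4-\kappa)}{2\kappa}}\,
|x-y|^{\frac2\kappa}\,|R(x)R(y)|^{\frac\nu\kappa}\,|\Delta|^{\frac{\nu^2}{2\kappa}}.
\end{equation}

\begin{thm}\label{thm:mart}
Let $\kappa>0$, and let $f$ be a smooth solution on $(0,\pi)\times(0,\infty)$ of
\begin{equation}\label{eq:lame}
\frac\kappa2\,\partial_u^2f+4\,\zeta_1(u)\,\partial_uf-8\,\partial_tf=0 .
\end{equation}
Then $Z\,f(u,t)$ is a local martingale until one of the marked points is swallowed.
\end{thm}

For $\kappa=4$, equation~\eqref{eq:lame} is the heat equation for $\theta_1(u)f$, which accounts for the theta quotients above. For $\kappa=6$ we have the following solution.

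\begin{prop}\label{prop:pde}
The function $f=(\theta_1')^{-1/6}\,\theta_1(u)^{-1/3}\,\phi(u,t)$ solves~\eqref{eq:lame} with $\kappa=6$.
\end{prop}

We prove Theorem~\ref{thm:mart} in Section~\ref{sec:loewner}. Section~\ref{sec:theta} contains the proofs of Proposition~\ref{prop:pde} and Corollary~\ref{cor:asymp}, and Section~\ref{sec:perc} that of Theorem~\ref{thm:main}.

\section{Loewner evolution of the elliptic parameters}\label{sec:loewner}

In this section we determine how $t$ and $u$ move under the Loewner flow, and then relate $u$ to the harmonic measures $\omega_1,\omega_2$.

\subsection{The Abel map}

Let $\Phi(\xi)$ be the multiple of $\int_{\lambda_1}^\xi\mathrm d\xi/\sqrt{R}$ that increases by $\pi$ along the real line. It identifies the curve of $\sqrt R$ with $\mathbb C/(\pi\mathbb Z+it\mathbb Z)$, and $\xi$ is an even elliptic function of $\Phi$. Write
\[
X=\Phi(x),\qquad Y=\Phi(y),\qquad \rho=\Phi'(x).
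\]
Then $u\equiv\pm(X-Y)$ modulo $\pi$.

\begin{lem}\label{lem:abel}
We have $\partial_st=-8\rho^2$ and
\begin{equation}\label{eq:abel}
\partial_s\Phi(\xi)+\frac{2\Phi'(\xi)}{\xi-x}=2\rho^2\Big(\zeta_1\big(\Phi(\xi)-X\big)+\zeta_1\big(\Phi(\xi)+X\big)\Big).
\end{equation}
\end{lem}

\begin{proof}
The left side is the velocity of $\Phi(\xi)$ when $\xi$ moves with the flow. View it as a function of $p=\Phi(\xi)$. It is odd and $\pi$-periodic, and it increases by $i\partial_st$ under $p\mapsto p+it$. It is regular over $\xi=\infty$, and also at the branch points, because these move with the flow. Its only poles are therefore $p\equiv\pm X$, with residue $2\rho^2$. The difference of the two sides of~\eqref{eq:abel} is thus entire, with an elliptic derivative. Being odd and periodic, it vanishes. Finally, $\zeta_1(p+it)=\zeta_1(p)-2i$ gives $\partial_st=-8\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mart}]
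By~\cite[Theorem~6]{SW}, $Z$ is a positive local martingale: it is the one associated with the weight $2$ at $y$ and the weights $2\nu$ at $\lambda_1,\lambda_2$. Write $\Phi''=\Phi''(x)$, and note that $R'(x)/R(x)=-2\Phi''/\rho$. Under the law weighted by $Z$, the driving function has drift
\[
\kappa\,\partial_x\log Z=\frac2{x-y}+\Big(4-\frac\kappa2\Big)\frac{\Phi''}{\rho}.
\]
We need two identities:
\begin{align*}
(\partial_s\Phi)(x)&=2\rho^2\zeta_1(2X)-3\Phi'',\\
\frac{\rho}{x-y}&=\rho^2\big(\zeta_1(X-Y)+\zeta_1(X+Y)-\zeta_1(2X)\big)-\tfrac12\Phi''.
\end{align*}
The first is the constant term of~\eqref{eq:abel} at $\xi=x$. In the second, both sides are elliptic in $Y$, with the same principal parts and the same constant term at $Y=X$.

By It\^o's formula, the drift of $X$ equals
\[
\rho\,\kappa\,\partial_x\log Z+(\partial_s\Phi)(x)+\tfrac\kappa2\Phi''=2\rho^2\big(\zeta_1(X-Y)+\zeta_1(X+Y)\big).
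\]
By~\eqref{eq:abel}, $\partial_sY=2\rho^2(\zeta_1(Y-X)+\zeta_1(Y+X))$. The terms containing $X+Y$ cancel in the difference. Since $\zeta_1$ is odd and $\pi$-periodic, we obtain
\[
\mathrm du=\pm\sqrt\kappa\,\rho\ud B+4\rho^2\zeta_1(u)\ud s,\qquad \mathrm dt=-8\rho^2\ud s .
\]
Hence $f(u,t)$ is a local martingale under the weighted law, which is the assertion.
\end{proof}

\subsection{Harmonic measures}

In the half-plane, if $I$ has endpoints $x$ and $y$, then
\begin{equation}\label{eq:sin}
\sin\pi\omega_j=\frac{|x-y|\,\Im\lambda_j}{|x-\lambda_j|\,|y-\lambda_j|},
\qquad
|\Delta|=(4\Im\lambda_1\Im\lambda_2)^3\,\frac{k^2}{k'^4}.
\end{equation}
Let $r_j=2\Im\lambda_j/|g_s'(\lambda_j)|$ be the conformal radius of the slit domain seen from the $j$th marked point. For $\kappa=6$, formulas~\eqref{eq:Z} and~\eqref{eq:sin} give
\[
Z=\mathrm{const}\cdot(r_1r_2)^{-5/48}(\sin\pi\omega_1\sin\pi\omega_2)^{1/6}\,k^{1/24}k'^{-1/12}.
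\]
Since $k^{1/24}k'^{-1/12}(\theta_1')^{-1/6}=(\theta_2\theta_3)^{-1/12}\theta_4^{-1/3}$, the function $f$ of Proposition~\ref{prop:pde} satisfies
\begin{equation}\label{eq:ZR}
Zf=\mathrm{const}\cdot(r_1r_2)^{-5/48}\,\cR .
\end{equation}

\begin{lem}\label{lem:tan}
For $0<u<\pi$,
\[
\cot\frac{\pi\omega_1}2\,\cot\frac{\pi\omega_2}2=\bigg(\frac{\theta_1(u/2)\,\theta_4(u/2)}{\theta_2(u/2)\,\theta_3(u/2)}\bigg)^2 .
\]
\end{lem}

\begin{proof}
Let the complement of $I$ be the interval $(y,x)$. Move both endpoints with velocity $|\xi-\lambda_1||\xi-\lambda_2|$, which preserves $u$. By~\eqref{eq:sin}, the derivative of $\log\cot(\pi\omega_1/2)$ is
\[
\frac{|x-\lambda_2||y-\lambda_1|-|y-\lambda_2||x-\lambda_1|}{x-y}.
\]
This is antisymmetric in $\lambda_1,\lambda_2$, so the product of the cotangents depends only on $(u,t)$.

We may therefore take $\lambda_1=i$, $\lambda_2=i\Lambda$ with $\Lambda>1$, and $y=-x$. The product is then $x^2/\Lambda$. The definition of $u$ says that $x=\operatorname{sc}(K_1u/\pi)$, for the modulus with complement $1/\Lambda=(1-k)/(1+k)$ and quarter period $K_1$. By Landen's transformation this modulus has nome $q^{1/2}$. Hence $x^2/\Lambda$ is the square of $\theta_1(u/2)/\theta_2(u/2)$ at nome $q^{1/2}$, and the product formulas for theta functions give the claim.
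\end{proof}

Lemma~\ref{lem:tan} shows that $\sin\pi\omega_1\sin\pi\omega_2\sim\theta_4^4u^2$ as $u\to0$, and likewise with $\pi-u$ as $u\to\pi$. This proves that~\eqref{eq:R} reduces to~\eqref{eq:Rpm}. Put
\[
\Pi=\Big(\sin\frac{\pi\omega_1}2\,\sin\frac{\pi\omega_2}2\Big)^{1/3}.
\]
The lemma and the duplication formula $\theta_1'\,\theta_1(u)=2\prod_{j=1}^4\theta_j(u/2)$ turn~\eqref{eq:R} into
\begin{equation}\label{eq:R2}
\cR=\Pi\cdot\sqrt{\frac38}\;\frac{(\theta_2\theta_3)^{1/4}}{\big(\theta_2(u/2)\,\theta_3(u/2)\big)^{2/3}}\;\phi(u,t),\qquad 0\le u<\pi .
\end{equation}

\begin{remark}
By Lemma~\ref{lem:one} below, $\cR/\Pi$ is the probability that the two points are connected, divided by the product of the probabilities that each is connected to $I$. By~\eqref{eq:R2}, this ratio depends on the arc only through $\mu(I)$, and not on its position.
\end{remark}

\section{The theta integral}\label{sec:theta}

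We now study $\phi$. We first show that its contour can be moved, then derive the differential equation, and finally treat the limits $t\to0$ and $t\to\infty$.

\subsection{Moving the contour}

For real $v$ and $|\Re w|<\pi/2$, a strip in which $\theta_3$ has no zeros, put
\[
\Omega(v,w)=\frac{(\theta_1')^2\,F(v,w)}{\theta_1(v-w)^2}.
\]
This function is $\pi$-periodic in $v$. Poisson summation and the triple product give
\[
\theta_3(x)=\sqrt{\tfrac\pi t}\,e^{-x^2/t}\,T(x),\qquad
\Theta(y)=\sqrt{\tfrac{8\pi}{3t}}\,e^{-2y^2/(3t)}\,\widetilde T(y),\qquad
\frac{\theta_1(x)}{\theta_1'}=\frac t\pi\,e^{-x^2/t}\,S(x),
\]
where, with $\tilde q=e^{-\pi^2/t}$,
\begin{align*}
T(x)&=\sum_{m\in\mathbb Z}\tilde q^{\,m^2}e^{2\pi mx/t}
=\prod_{n\ge1}(1-\tilde q^{2n})(1+\tilde q^{2n-1}e^{2\pi x/t})(1+\tilde q^{2n-1}e^{-2\pi x/t}),\\
\widetilde T(y)&=\sum_{m\in\mathbb Z}\tilde q^{\,8m^2/3}e^{8\pi my/(3t)},\\
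S(x)&=\sinh\frac{\pi x}t\,\prod_{n\ge1}\frac{(1-\tilde q^{2n}e^{2\pi x/t})(1-\tilde q^{2n}e^{-2\pi x/t})}{(1-\tilde q^{2n})^2}.
\end{align*}
The Gaussian factors combine according to
\[
\tfrac23v^2-\tfrac43(v+u)^2+(w+u)^2-\tfrac12w^2+\tfrac23\big(u+2v-\tfrac32w\big)^2=\tfrac13u^2+2(v-w)^2 .
\]
Therefore
\begin{equation}\label{eq:dual}
\Omega=\sqrt{\frac83}\,\Big(\frac\pi t\Big)^{5/12}e^{-u^2/(3t)}\;\frac{\pi^2}{t^2}\,\frac{\widetilde F(v,w)}{S(v-w)^2},
\qquad
\widetilde F=\frac{T(v)^{2/3}\,T(w+u)}{T(v+u)^{4/3}\,T(w)^{1/2}}\,\widetilde T\big(u+2v-\tfrac32w\big).
\end{equation}
Each factor in the product for $T(w)$ has positive real part in the strip, so $T(w)^{1/2}$ is $it$-periodic there. It follows that $\Omega$ is $it$-periodic in $w$.

For $|v|<\pi/2$ and $|c|<\pi/2$, define
\[
J_\pm(v)=\int_{-t/2}^{t/2}\Omega(v,c+i\sigma)\ud\sigma,\qquad \pm(c-v)>0 .
\]
By periodicity, $J_+$ and $J_-$ do not depend on $c$. In particular they are smooth in $(v,u,t)$, which shows that the inner integral in~\eqref{eq:phi} is bounded and that $\phi$ is smooth.

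\begin{lem}\label{lem:contour}
For every $c\in(-\pi/2,\pi/2)$,
\begin{equation}\label{eq:phic}
\phi=F(c,c)+\frac1{6\pi}\bigg(\int_{-\pi/2}^cJ_+(v)\ud v+\int_c^{\pi/2}J_-(v)\ud v\bigg).
\end{equation}
\end{lem}

\begin{proof}
For $c=0$ this is~\eqref{eq:phi}. The theta factors of $F$ that depend on $v$ are the power $-4/3$ of those that depend on $w$. Hence $\partial_vF=-\frac43\partial_wF$ on the diagonal, and $\frac{\mathrm d}{\mathrm dv}F(v,v)=-\frac13\partial_wF(v,v)$. The residue theorem gives
\begin{equation}\label{eq:jump}
J_+(v)-J_-(v)=2\pi\,\partial_wF(v,v)=-6\pi\,\frac{\mathrm d}{\mathrm dv}F(v,v).
\end{equation}
So the right side of~\eqref{eq:phic} has zero derivative in $c$.
\end{proof}

\subsection{The differential equation}

Let
\[
\cH=\partial_u^2+\tfrac43\zeta_1(u)\partial_u-\tfrac83\partial_t,\qquad
N=(\theta_1')^{-1/6}\theta_1(u)^{-1/3},\qquad
V(v)=\zeta_3(v+u)-\zeta_1(u).
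\]
Equation~\eqref{eq:lame} at $\kappa=6$ is $\cH f=0$.

\begin{lem}\label{lem:source}
The function $K=N\Omega$ satisfies
\begin{equation}\label{eq:source}
\cH K+\tfrac43\,\partial_v\big(V(v)K\big)+\tfrac43\,\partial_w\big(V(w)K\big)=0 .
\end{equation}
\end{lem}

\begin{proof}
List the theta factors of $K$ as
\[
\theta_1(u),\quad\theta_3(v+u),\quad\theta_3(w+u),\quad\theta_3(v),\quad\theta_3(w),\quad\theta_1(v-w).
\]
Let $a_1,\dots,a_6$ be the corresponding values of $\theta'/\theta$, let $b_1,\dots,b_6$ be those of $\theta''/\theta$, and put $b_0=\theta_1'''/\theta_1'$. The logarithmic derivatives of $K/\Theta$ are
\begin{gather*}
\ell_u=-\tfrac13a_1-\tfrac43a_2+a_3,\qquad
\ell_v=-\tfrac43a_2+\tfrac23a_4-2a_6,\qquad
\ell_w=a_3-\tfrac12a_5+2a_6,\\
4\ell_t=\tfrac{11}6b_0-\tfrac13b_1-\tfrac43b_2+b_3+\tfrac23b_4-\tfrac12b_5-2b_6 .
\end{gather*}
Divide the left side of~\eqref{eq:source} by $K/\Theta$. The terms in $\Theta''$ cancel, because $\partial_t\Theta=\frac38\Theta''$. The coefficient of $\Theta'$ is
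\[
2\ell_u+\tfrac43a_1+\tfrac83(a_2-a_1)-2(a_3-a_1)=0 .
\]
Using $a_j'=b_j-a_j^2$, we find that the squares $a_j^2$ cancel in the coefficient of $\Theta$, which equals
\begin{multline}\label{eq:coef}
\tfrac89(a_1a_2+a_2a_4-a_1a_4)-\tfrac23(a_1a_3+a_3a_5-a_1a_5)\\
-\tfrac83(a_2a_3+a_2a_6-a_3a_6)-\tfrac13b_1+\tfrac73b_3-\tfrac83\ell_t .
\end{multline}
The Frobenius--Stickelberger identity states that, for $x_1+x_2+x_3=0$,
\[
\Big(\sum_j\zeta_1(x_j)\Big)^2+\sum_j\zeta_1'(x_j)=b_0 .
\]
Shifting two of the arguments by opposite half-periods, it also holds with $\zeta_3$ in those two places. So the three brackets in~\eqref{eq:coef} equal
\[
\tfrac12(b_1+b_2+b_4-b_0),\qquad\tfrac12(b_1+b_3+b_5-b_0),\qquad\tfrac12(b_2+b_3+b_6-b_0).
\]
The first five terms of~\eqref{eq:coef} then add up to
\[
\tfrac{11}9b_0-\tfrac29b_1-\tfrac89b_2+\tfrac23b_3+\tfrac49b_4-\tfrac13b_5-\tfrac43b_6=\tfrac83\ell_t .\qedhere
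\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pde}]
Integrate~\eqref{eq:source} over a vertical period from $w_0$ to $w_0+it$. Note that $V(w)K$ has no pole at the zeros of $\theta_3(w+u)$. Since $V(w+it)=V(w)-2i$, the last term of~\eqref{eq:source} contributes $-\frac83iK(w_0)$. This is exactly the term produced when $\cH$ acts on the moving endpoint $w_0+it$. Hence
\[
\cH(NJ_\pm)=-\tfrac43\,\partial_v\big(V(v)\,NJ_\pm\big).
\]
Put $d(v)=NF(v,v)$. Integrate in $v$ as in~\eqref{eq:phic}. The boundary terms at $\pm\pi/2$ cancel by periodicity, and~\eqref{eq:jump} gives
\[
\cH(N\phi)=\cH d(c)+\tfrac43V(c)\,d'(c).
\]
The right side is the coefficient of $(v-w)^{-2}$ in the left side of~\eqref{eq:source} at $v=w=c$. Indeed, the term $2V'd$ coming from the divergence cancels against the term coming from $(V(v)-V(w))\,\partial_v(v-w)^{-2}$. So $\cH(N\phi)=0$.
\end{proof}

\subsection{Degenerations}

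By~\eqref{eq:dual} and Lemma~\ref{lem:contour}, we have $\phi=\sqrt{8/3}\,(\pi/t)^{5/12}e^{-u^2/(3t)}\,\psi$, where
\begin{equation}\label{eq:psi}
\psi=\widetilde F(c,c)+\frac{\pi}{6t^2}\int_{c-\pi/2}^{c+\pi/2}\int_{-t/2}^{t/2}\frac{\widetilde F(v,c+i\sigma)}{S(v-c-i\sigma)^2}\ud\sigma\ud v .
\end{equation}

\begin{lem}\label{lem:psi}
As $t\to0$, the function $\psi$ is bounded uniformly in $u\in[0,\pi]$, and it tends to $1$ uniformly in $u\in[0,3\pi/4]$.
\end{lem}

\begin{proof}
Take $c=t-u/2$, and write $v=c+\eta$ with $|\eta|\le\pi/2$. For $\pm\eta>0$, move the inner contour to $\Re w=c\mp t/2$. On these lines,
\[
|S(v-w)|^{-2}\le Ce^{-2\pi|\eta|/t},\qquad |T(w)|^{-1}\le C,\qquad|T(w+u)|\le C .
\]
For real $|x|\le3\pi/2$ we have $T(x)\asymp e^{2\pi(|x|-\pi/2)_+/t}$. For $|\Re y|\le3\pi$ we have $|\widetilde T(y)|\le Ce^{8\pi(|\Re y|-\pi)_+/(3t)}$. Hence $|\widetilde F|\le Ce^{\pi e(\eta)/t}$, with
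\[
e(\eta)=\tfrac43\big(|\eta-\tfrac u2|-\tfrac\pi2\big)_+-\tfrac83\big(|\eta+\tfrac u2|-\tfrac\pi2\big)_++\tfrac83\big(|2\eta+\tfrac34u|-\pi\big)_+ .
\]
We claim that $e(\eta)\le\frac43|\eta|$. For $\eta\le0$, the third term vanishes and the first is at most $\frac43|\eta|$. For $\eta\ge0$, the first term vanishes. If the third does not, then the second does not either, and
\[
e(\eta)=\tfrac83\eta+\tfrac23u-\tfrac43\pi\le\tfrac83\eta-\tfrac23\pi\le\tfrac43\eta .
\]
So the integrand in~\eqref{eq:psi} is $O(e^{-2\pi|\eta|/(3t)})$, and $\psi$ is bounded.

If $u\le3\pi/4$ and $\eta/t$ stays bounded, then $\widetilde F\to1$ and $S(x)/\sinh(\pi x/t)\to1$ uniformly. The integral of $\sinh^{-2}$ over a vertical period is zero. Dominated convergence, in the variables $\eta/t$ and $\sigma/t$, gives $\psi\to1$.
\end{proof}

\begin{prop}\label{prop:split}
As $t\to0$, we have $\cR-\Pi\to0$ uniformly over all arcs $I$.
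\end{prop}

\begin{proof}
Uniformly for $0\le u\le3\pi/4$, both $\theta_2(u/2)$ and $\theta_3(u/2)$ are asymptotic to $\sqrt{\pi/t}\,e^{-u^2/(4t)}$. In this range, \eqref{eq:R2} and Lemma~\ref{lem:psi} give $\cR/\Pi\to1$.

Let $3\pi/4\le u<\pi$. Bounding each sine by the tangent, Lemma~\ref{lem:tan} gives
\[
\Pi\le\bigg(\frac{\theta_2(u/2)\,\theta_3(u/2)}{\theta_1(u/2)\,\theta_4(u/2)}\bigg)^{2/3}.
\]
Here $\theta_1(u/2)$ and $\theta_4(u/2)$ are asymptotic to $\sqrt{\pi/t}\,e^{-(\pi-u)^2/(4t)}$, while $\theta_2(u/2)$ and $\theta_3(u/2)$ are at most $C\sqrt{\pi/t}\,e^{-u^2/(4t)}$. By~\eqref{eq:R2} and the boundedness of $\psi$, both $\Pi$ and $|\cR|$ are at most
\[
C\exp\Big(-\frac{u^2-(\pi-u)^2}{3t}\Big)\le Ce^{-\pi^2/(6t)} .
\]
The case $u=\pi$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asymp}]
As $t\to\infty$, we have $F(0,0)\to1$ and $\Omega(v,i\sigma)\to\sin^{-2}(v-i\sigma)$. Moreover $|\Omega|\le Ce^{-|\sigma|/2}$ for $1\le|\sigma|\le t/2$, and the part $|\sigma|\le1$ of the contour can be bent away from $v$. Since $\int_{\mathbb R}\sin^{-2}(v-i\sigma)\ud\sigma=2$, we get $\phi\to4/3$. Together with $\theta_2\theta_3\sim k^{1/2}$, this gives the first assertion.

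Now let $t\to0$. The wired limit follows from Proposition~\ref{prop:split}. In the free case,
\[
\cR_{\mathrm{free}}\sim e^{-\pi^2/(3t)}\,\psi(\pi,t),\qquad e^{-\pi^2/t}\sim\frac{1-k^2}{16}.
\]
Take $c=-\pi/2+At$ in~\eqref{eq:psi}, with $A\ge1$ fixed, and put $P=e^{-2\pi(v+\pi/2)/t}$ and $W=e^{-2\pi(w+\pi/2)/t}$. The domination in Lemma~\ref{lem:psi} still applies, and
\[
\widetilde F\to\frac{P^{4/3}(1+W)^{1/2}}{(1+P)^{2/3}\,W},\qquad S(v-w)^{-2}\to\frac{4PW}{(P-W)^2}.
\]
The average of the product of these limits over $|W|=e^{-2\pi A}$ is $4P^{1/3}(1+P)^{-2/3}$ if $P>|W|$, and it is $O(P^{1/3})$ if $P<|W|$. The diagonal term is $O(|W|^{1/3})$. The limit of $\psi$ does not depend on $A$, so we may let $A\to\infty$:
\[
\lim_{t\to0}\psi(\pi,t)=\frac1{12}\int_0^\infty\frac{4P^{1/3}}{(1+P)^{2/3}}\,\frac{\mathrm dP}P=\frac{\Gamma(1/3)^2}{3\,\Gamma(2/3)} .\qedhere
\]
\end{proof}

\section{$\SLE_6$ martingales and percolation}\label{sec:perc}

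We explore the configuration until the two points are separated. At that time the connectivity is a product of one-point functions, and by Proposition~\ref{prop:split} so is our martingale.

\subsection{The exploration process}

We use the following standard description of the scaling limit by a branching $\SLE_6$~\cite{LSW,CN,She}.
\begin{enumerate}
\item[(E1)] For $\lambda\in D$, the exploration towards $\lambda$ is a radial $\SLE_6$ started from an endpoint of $I$, or from any boundary point in the wired and free cases. Let $D_s^\lambda$ be the unexplored component containing $\lambda$ when its conformal radius has decreased by the factor $e^{-s}$. Its boundary consists of a connected open arc $I_s^\lambda$ and a closed arc, one of which may be empty.
\item[(E2)] Let $\vartheta_s$ be $2\pi$ times the harmonic measure of $I_s^\lambda$ seen from $\lambda$. Then
\[
\mathrm d\vartheta_s=\sqrt6\ud B_s+\cot(\vartheta_s/2)\ud s ,
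\]
with instantaneous reflection at $0$ and $2\pi$. Near each endpoint this is comparable to a Bessel process of dimension $5/3$. So the drift is integrable, there is no local time term, and the endpoints are visited on a set of times of measure zero.
\item[(E3)] The explorations towards two points agree until they separate the points. At a stopping time, the unexplored components carry independent percolation configurations, with the boundary conditions left by the exploration.
\end{enumerate}
We also use the one-point estimate for radial $\SLE_6$~\cite{AKL,MZ}: the curve passes within distance $\delta$ of a given interior point, other than its target, with probability at most $C\delta^{1/4}$.

The next lemma is essentially known~\cite{LSW,Con}. We include a proof of the form that we need.

\begin{lem}\label{lem:one}
There is a constant $c_0>0$ with the following property. If $r$ is the conformal radius of $D$ and $\omega$ is the harmonic measure of $I$, both seen from $\lambda$, then
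\[
\lim_{\varepsilon\to0}\varepsilon^{-5/48}\,\bP_I[B(\lambda,\varepsilon)\leftrightarrow I]=c_0\,r^{-5/48}\sin^{1/3}\frac{\pi\omega}2 .
\]
\end{lem}

\begin{proof}
By conformal invariance and monotonicity in $\varepsilon$, it suffices to treat the centre of the unit disk. Denote the probability by $p(\varepsilon,\vartheta)$, where $\vartheta=2\pi\omega$.

The function $h(\vartheta)=\sin^{1/3}(\vartheta/4)$ satisfies $3h''+\cot(\vartheta/2)h'=-\frac5{48}h$ and $h'(2\pi)=0$. Kill the diffusion (E2) at $0$ and transform it by $h$. The result is a positive recurrent diffusion, whose invariant law $m$ is proportional to $h^2\sin^{2/3}(\vartheta/2)\ud\vartheta$. For small fixed $\eta$, Cardy's formula shows that $p(\eta,\cdot)/h$ is bounded. Hence
\[
\lim_{s\to\infty}e^{5s/48}\,\bE_\vartheta\big[p(\eta,\vartheta_s);\ \text{not killed by time }s\big]=h(\vartheta)\,a(\eta),
\qquad a(\eta):=\int\frac{p(\eta,\cdot)}h\ud m\in(0,\infty).
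\]
Choose $s$ with $\varepsilon e^s=\eta(1\mp C\eta)$. By Koebe's distortion theorem, the uniformising map of $D_s^0$ sends $B(0,\varepsilon)$ into, respectively onto a superset of, $B(0,\eta)$. The arc $I_s^0$ is connected to $I$ exactly when the diffusion has not been killed. So all limit points of $\varepsilon^{-5/48}p(\varepsilon,\vartheta)$ lie between the two numbers $(\eta(1\pm C\eta))^{-5/48}a(\eta)h(\vartheta)$. Their ratio tends to $1$ as $\eta\to0$.
\end{proof}

In particular, an open path joins $B(\lambda,\varepsilon)$ to $\partial B(\lambda,d)$ with probability at most $C(\varepsilon/d)^{5/48}$.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\tau$ be the time at which the exploration separates $\lambda_1$ from $\lambda_2$. Let $D_j$ be the component of $\lambda_j$ at that time and $I_j$ its open arc. Write $\hat r_j$ for the conformal radius of $D_j$ and $\hat\omega_j$ for the harmonic measure of $I_j$, both seen from $\lambda_j$. Put
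\[
d_j=\operatorname{dist}(\lambda_j,\partial D_j),\qquad
O_j=\hat r_j^{-5/48}\sin^{1/3}\frac{\pi\hat\omega_j}2 .
\]

\emph{Step 1: integrability.} Up to time $\tau$, the exploration is part of the radial $\SLE_6$ aimed at $\lambda_2$. The one-point estimate shows that $\tau$ is finite and that $\bP[d_1\le\delta]\le C\delta^{1/4}$. The same holds for $d_2$. Since $5/24<1/4$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:int}
\bE\big[(d_1d_2)^{-5/48}\big]\le\bE\big[d_1^{-5/24}\big]^{1/2}\,\bE\big[d_2^{-5/24}\big]^{1/2}<\infty .
\end{equation}

\emph{Step 2: the connectivity.} Condition on the exploration up to $\tau$. If $I_1$ and $I_2$ are both non-empty, they are connected to each other, because they arise from a single open arc. So, for $\varepsilon<\min(d_1,d_2)$, the two balls are connected if and only if each ball $B(\lambda_j,\varepsilon)$ is connected to $I_j$ in $D_j$. By (E3) and Lemma~\ref{lem:one}, the conditional probability of connection, multiplied by $\varepsilon^{-5/24}$, tends to $c_0^2O_1O_2$.

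We have $d_j\le|\lambda_1-\lambda_2|$. Hence, for $\varepsilon<|\lambda_1-\lambda_2|/2$, a connection forces an open path from $B(\lambda_j,\varepsilon)$ to $\partial B(\lambda_j,d_j/2)$ whenever $\varepsilon<d_j/2$. The renormalised conditional probability is therefore at most $C(d_1d_2)^{-5/48}$. By~\eqref{eq:int} and dominated convergence,
\begin{equation}\label{eq:prob}
\lim_{\varepsilon\to0}\varepsilon^{-5/24}\,\bP_I[B(\lambda_1,\varepsilon)\leftrightarrow B(\lambda_2,\varepsilon)]=c_0^2\,\bE[O_1O_2].
\end{equation}

\emph{Step 3: the martingale.} For $s<\tau$, let $M_s=(r_1r_2)^{-5/48}\,\cR$, where all quantities are computed in the unexplored domain with its open arc. Map this domain to the unit disk, with $\lambda_1$ at the origin and the tip at $1$. Then $\cR$ is a function of the image of $\lambda_2$ and of $\vartheta\in[0,2\pi]$.

This function is smooth up to both endpoints. Indeed, $\phi$ is smooth, and each of $\sin\pi\omega_1$, $\sin\pi\omega_2$, and $\theta_1(u)$ is analytic in $\vartheta$, positive in the interior, and has simple zeros at $0$ and $2\pi$. By (E2), It\^o's formula applies, and $M$ has an absolutely continuous drift.

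While $0<\vartheta<2\pi$, radial $\SLE_6$ is locally a time change of chordal $\SLE_6$~\cite{SW}. At such times the drift vanishes, by Theorem~\ref{thm:mart}, Proposition~\ref{prop:pde}, and~\eqref{eq:ZR}. The remaining times have measure zero. Hence $M$ is a local martingale on $[0,\tau)$.

\emph{Step 4: optional stopping.} The modulus $t$ decreases along the exploration. By continuity and Proposition~\ref{prop:split}, $\cR$ is bounded over all configurations whose modulus is at most the initial one. Thus $|M_s|\le C(d_1d_2)^{-5/48}$, which is integrable by~\eqref{eq:int}.

As $s\uparrow\tau$, the image of $\lambda_2$ tends to the unit circle, so $k\to1$ and $t\to0$. By (E1) and (E2), applied to each of the two branches, $r_j\to\hat r_j$ and $\omega_j\to\hat\omega_j$. Proposition~\ref{prop:split} now gives $M_s\to O_1O_2$. Therefore
\[
\bE[O_1O_2]=M_0=(r_1r_2)^{-5/48}\,\cR ,
\]
where the right side refers to the initial configuration. Insert this in~\eqref{eq:prob}. By Lemma~\ref{lem:one}, the denominator in Theorem~\ref{thm:main} is asymptotic to $c_0^2\,\varepsilon^{5/24}(r_1r_2)^{-5/48}$. This proves the theorem.\qed

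\subsection{Other values of $\kappa$}

Theorem~\ref{thm:mart} holds for every $\kappa$. The exponent of $|g_s'(\lambda_j)|$ in~\eqref{eq:Z} equals $(8-\kappa)(3\kappa-8)/(32\kappa)$, the codimension of the $\CLE_\kappa$ gasket. We therefore expect equation~\eqref{eq:lame} to govern the two-point function of gaskets for all $\kappa\in(8/3,8)$. We have not proved this, and the cancellations in Lemma~\ref{lem:source} are specific to $\kappa=6$. We have also not compared~\eqref{eq:Rpm} term by term with the conformal block expansions of~\cite{DJNS,JSW}.

\end{document}
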